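\documentclass[12pt,oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{geometry,mathrsfs,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\FF}{\mathbb F}
\newcommand{\bG}{\mathbf G}
\newcommand{\DD}{\mathscr D}

\begin{document}

\title{Shattered Matrix Models and the Limits of Free Transport}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Guionnet and Shlyakhtenko proved that a self-adjoint $n$-tuple $Z$ generates a free group factor if its conjugate variables $\xi$ are close to $Z$ in an analytic norm. We show that this norm cannot be replaced by the operator norm, even for limits of polynomial matrix models. For every $n\ge2$ and $\varepsilon>0$ we construct a polynomial potential such that every maximizer of the relative free entropy, and every limit law of the matrix model, satisfies $\|\xi_j-Z_j\|\le\varepsilon$ and generates a II$_1$ factor which is not a free group factor. Thus Voiculescu's conjecture on polynomial potentials fails for the laws that the matrix model selects, and it fails for uniformly small perturbations of the quadratic potential. The reason is that the Gibbs measure splits into exponentially many well separated clusters.
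\end{abstract}
\maketitle

\section{Introduction.}

\subsection{Recognizing free group factors by transport.}
The conjugate variables $\xi_j=\partial_j^*(1\otimes1)$ of a self-adjoint tuple $Z=(Z_1,\dots,Z_n)$ take the place of the logarithmic gradient of a density. A free semicircular family is characterized by $\xi=Z$. The main theorem of Guionnet and Shlyakhtenko \cite{GS} is a stable form of this characterization. Suppose that $\xi=Z+\DD W(Z)$, where $\DD$ is the cyclic gradient, and that $\DD W$ is small in the analytic norm
\[
\Big\|\sum_q\lambda_q\,q\Big\|_A=\sum_q|\lambda_q|A^{\deg q}\qquad(q\text{ runs over monomials}).
\]
Then $Z$ is the image of a semicircular family under an invertible monotone transport map, so that $W^*(Z)\cong L(\FF_n)$.

This perturbative theorem was extended to non-tracial states \cite{Ne} and to infinitely many variables \cite{NZ}. Isomorphism theorems without analytic smallness were obtained by Dabrowski, Guionnet and Shlyakhtenko \cite{DGS}, by Jekel \cite{Je}, and by Jekel, Li and Shlyakhtenko \cite{JLS}; see also \cite{JNP}. These assume uniform convexity, a condition on the second derivative of the potential. It is natural to ask whether closeness of $\xi$ to $Z$ in operator norm would be enough. A stronger hypothesis of the same kind is smallness of $\DD W$ in the uniform norm
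\[
|P|_A=\sup\{\|P(X)\|:X_j=X_j^*,\ \|X_j\|\le A\}\le\|P\|_A .
\]
The supremum is the same over matrices as over Hilbert space operators.

\subsection{Free Gibbs laws without convexity.}
Voiculescu conjectured that the free Gibbs law of a polynomial potential $V$ generates $L(\FF_n)$ with no smallness assumption at all (\cite[p.~240]{V4}; see \cite[\S4.2]{GS}). Without convexity one must say which law is meant. The Schwinger--Dyson equation $\xi=\DD V(Z)$ only describes critical points, and it can have many solutions even for $n=1$. The laws relevant to the matrix model
\[
d\mu_V^{(N)}(X)=\frac1{Z_N^V}e^{-N\Tr V(X)}\,dX,\qquad X\in(M_N^{sa})^n,
\]
are the limit points of its empirical laws and the global maximizers of $\chi_V(\tau)=\chi(\tau)-\tau(V)$, where $\chi$ is microstates free entropy. Guionnet and Maurel-Segala \cite{GMS} showed that for confining potentials the limit points are bounded and solve the Schwinger--Dyson equation. The isomorphism of the free group factors \cite{OA} makes the rank in the conjecture irrelevant, but does not decide it.

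\subsection{The main results.}
We answer both questions negatively with one example. Call a bounded law $\tau$ \emph{stably free} if $W^*(\tau)*\mathcal P\cong L(\FF_r)$ for some $2\le r\le\infty$ and some tracial von Neumann algebra $\mathcal P$. The case $\mathcal P=\mathbb C$ is allowed.

\begin{thm}\label{main}
Let $n\ge2$, $A\ge5\sqrt n$ and $\varepsilon>0$. There is a self-adjoint polynomial $W$ with $|\DD_jW|_A\le\varepsilon$ for all $j$, such that $V=\frac12\sum X_j^2+W$ has the following properties.
\begin{enumerate}
\item The measures $\mu_V^{(N)}$ are well defined, and their empirical laws almost surely form a relatively compact sequence. The functional $\chi_V$ attains a finite maximum on the set of bounded laws.
\item Let the law of $Z$ be any maximizer of $\chi_V$ or, almost surely, any limit point of the empirical laws. Then $\|Z_j\|\le A$ and $\xi_j=Z_j+\DD_jW(Z)$. In particular $\|\xi_j-Z_j\|\le\varepsilon$.
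\item For every such $Z$, the algebra $W^*(Z)$ is a \textup{II}$_1$ factor which is not a free group factor. The law of $Z$ is not even stably free.
\item There is $c>0$ such that $\chi_V(\tau)\le\max\chi_V-c$ for all stably free $\tau$.
\end{enumerate}
\end{thm}

The range of $n$ is optimal, since a single variable with a conjugate variable generates $L(\mathbb Z)$. Along the family $\frac12\sum X_j^2+\beta W$, the conclusion of \cite{GS} holds for small $\beta$ and fails at $\beta=1$. Theorem \ref{main} rules out every invertible transport map from the semicircle law, whether monotone or not. We do not decide whether a non-invertible one exists.

\subsection{Shattering of the matrix model.}
The obstruction is geometric. Fix a metric for convergence of laws in moments, and let $\|\cdot\|_2$ be the normalized Hilbert--Schmidt norm. A set of matrix tuples is \emph{$\delta$-connected} if any two of its points are joined by a finite chain in the set whose steps have $\|\cdot\|_2$-length less than $\delta$. It is a \emph{$\delta$-cluster} if in addition the laws of its points form a set of diameter at most $\delta$.

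\begin{thm}\label{shatter}
The potential in Theorem \ref{main} and a constant $c>0$ can be chosen so that the following holds. For every $R$ there is $\delta>0$ such that, for all large $N$, every $\delta$-cluster of tuples of norm at most $R$ has $\mu_V^{(N)}$-measure at most $e^{-cN^2}$.
\end{thm}

In the regime of \cite{GS}, the Brenier map from the Gaussian measure $\mu^{(N)}$ to $\mu_V^{(N)}$ is asymptotically given by a fixed non-commutative function. Here no such approximation is possible.

\begin{cor}\label{lip}
Let $F^{(N)}$ be maps of $(M_N^{sa})^n$ which are Lipschitz for $\|\cdot\|_2$, uniformly in $N$. Then $\liminf_NW_2(F^{(N)}_*\mu^{(N)},\mu_V^{(N)})>0$, where $W_2$ is the Wasserstein distance for $\|\cdot\|_2$.
\end{cor}

\subsection{The commutative picture.}
The following heuristic is not used in the proofs, but it explains them. Let $x,y,z$ be independent uniform points of a torus of high dimension. The leading binary digits of $y$ supply many more independent random variables than $y$ has coordinates. Let $H(x,y)$ be a spin glass energy whose couplings are the leading digits of $y$ and whose spins are much later digits of $x$. Consider the set on which $H(x,y)$, $H(y,z)$ and $H(z,x)$ are all large. Along a path in this set, the late digits of one of the three points change completely before any leading digits have changed. That point must therefore follow a long ridge in a frozen random landscape, and such ridges are very unlikely. So the set has only small components. We carry this out using only traces of non-commutative polynomials.

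Several ideas come from elsewhere. Connectedness of model spaces was introduced as an invariant of sofic group actions by Austin \cite{Au}, and was developed in \cite{Bo,ABS}; Lemma \ref{conn} is the free analog of Austin's result for Bernoulli shifts. Shattering and first moment bounds on configurations with prescribed overlaps come from random optimization \cite{AC,GaS,RV}. Glassy behavior in matrix models without disorder was studied by physicists \cite{CKPR}. The flow in Lemma \ref{flow}, which moves a long word while hardly moving the generators, is the device of \cite{OA}; see also \cite{Sh}. What we add is that it almost preserves Haar measure on matrices, and therefore produces ``digits''. The volume bounds for almost invariant subspaces follow \cite{V1}, and quantum walks without backtracking appear in \cite{HSW}.

\subsection{Organization of the paper.}
Section 2 fixes notation and proves that stably free laws have connected microstate spaces. Section 3 constructs a shattered model of unitary matrices. In Section 4 we place that model in a small corner of two self-adjoint matrices and deduce the main results. Section 5 lists open questions.

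\section{Notation and an obstruction to isomorphism.}

\subsection{Notation.}
We write $\tr$ for the normalized trace and $\PP$ for Haar measure on powers of $U(N)$. For a tuple or rectangular array $a=(a_i)$ of $N\times N$ matrices, $\|a\|_2^2$ is the \emph{average} of the numbers $\tr(a_i^*a_i)$, and $bac=(ba_ic)$. A Ginibre matrix has independent complex Gaussian entries of variance $1/N$. For a set $\mathcal U$ of laws, $\Gamma_{N,R}(\mathcal U)$ consists of the self-adjoint tuples with $\max_j\|X_j\|\le R$ whose law lies in $\mathcal U$. Upper bounds on measures refer to outer measure. In Sections 2 and 3 the letter $C$ denotes absolute constants. Throughout, $N\to\infty$ after all other parameters have been fixed.

We use Voiculescu's theorem that independent Haar unitaries are asymptotically free from each other and from any bounded deterministic matrices \cite{V2}. A sequence of Borel sets $\Theta_N\subset U(N)^k$ is an \emph{asymptotically free family} if $\sup_{x\in\Theta_N}|\tr w(x)|\to0$ for every $w\in\FF_k\setminus\{1\}$. We use the same term for sequences of points.

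\subsection{Microstates of stably free laws are connected.}

\begin{lem}\label{conn}
Let $\tau$ be a stably free law of norm at most $R$, and let $\delta>0$. There is an open neighborhood $\mathcal U$ of $\tau$ such that, for large $N$, the set $\Gamma_{N,R}(\mathcal U)$ lies in a single $\delta$-cluster of tuples of norm at most $R$.
\end{lem}

\begin{proof}
Let $\mathcal U_0$ be the ball of radius $\delta/2$ about $\tau$. If the lemma fails, there are $N_j\to\infty$ and tuples $X^j,Y^j$ whose laws tend to $\tau$ and which lie in different $\delta$-components of $\Gamma_{N_j,R}(\mathcal U_0)$. They define two embeddings of $W^*(\tau)$ in a tracial ultraproduct $\mathcal M$ of the algebras $M_{N_j}$.

The algebra $\mathcal P\subset L(\FF_r)$ embeds in $\mathcal M$. By asymptotic freeness, both embeddings therefore extend to $W^*(\tau)*\mathcal P=L(\FF_r)$. Let $S$ and $S'$ be the two images of a semicircular generating family, and choose a semicircular family $S''$ in $\mathcal M$ which is free from both. The families $S\cos t+S''\sin t$ and $S'\cos t+S''\sin t$, for $0\le t\le\pi/2$, define a pointwise $\|\cdot\|_2$-continuous path of embeddings joining the two given ones. Hence $(X^j)$ and $(Y^j)$ are joined in $\mathcal M$ by a finite chain of tuples of law $\tau$ with steps less than $\delta$. Lifting this chain to matrices of norm at most $R$ gives a contradiction.
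\end{proof}

\subsection{Volume estimates.}
Every set of $a\times b$ complex contractions contains a $\rho$-net for the operator norm with at most $(3/\rho)^{2ab}$ points, for $0<\rho\le1$. We also need the following standard bounds.

\begin{lem}\label{vol}
Let $0<\rho\le1$ and let $N$ be large.
\begin{enumerate}
\item A subset of $U(N)^k$ of $\|\cdot\|_2$-diameter at most $\rho$ has measure at most $(C\rho)^{kN^2}$.
\item $\PP\{u\in U(N):\|u-1\|\le\rho\}\ge(\rho/C)^{N^2}$.
\item For projections $e,f$, we have $\PP\{x\in U(N)^k:\|exf\|_2\le\rho\}\le C^{kN^2}\rho^{2k\rk e\rk f}$.
\end{enumerate}
\end{lem}

\begin{proof}
In Weyl's integration formula use $|e^{is}-e^{it}|\le|s-t|$ and $|e^{it}-1|\ge2|t|/\pi$ on $[-\pi,\pi]$. Comparison with the GUE integral gives $\EE\exp(-N^2\|u-1\|_2^2/\rho^2)\le(C\rho)^{N^2}$, and (1) follows from Markov's inequality. For (2), multiply all angles by $\rho/\pi$ in the same formula.

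For (3), let $Y$ be Ginibre. The polar part of $Yf$ is distributed as $uf$ and is independent of $|Yf|$, whose norm is at most $3$ with probability at least $1/2$. Therefore
\[
\EE e^{-9N^2\|euf\|_2^2/\rho^2}\le2\,\EE e^{-N^2\|eYf\|_2^2/\rho^2}=2(1+\rho^{-2})^{-\rk e\rk f}.
\]
Apply Markov's inequality again.
\end{proof}

\section{Construction of a shattered unitary model.}

\subsection{Outline of the construction.}
This section proves the following theorem.

\begin{thm}\label{unitary}
There are $n_0\ge3$, $P\in\mathbb C[\FF_{n_0}]$ and $\delta>0$ such that $F=P^*P$ satisfies
\[
\int_{\mathcal C}e^{-N^2\tr F}\,d\PP\le e^{-N^2}\int_{U(N)^{n_0}}e^{-N^2\tr F}\,d\PP
\]
for all large $N$ and every $\delta$-cluster $\mathcal C\subset U(N)^{n_0}$.
\end{thm}

We build two polynomial functions of a unitary tuple. The first, $\bG(y)$, behaves like a large Gaussian array and supplies the couplings. The second, $M(x)$, is a block unitary which varies much faster than $\bG$ and supplies the spins. Together they define an energy $H(x,y)$. We bound from below the measure of the set where three cyclically arranged energies are large, and we bound from above the measure of its components. Finally we replace the constraints by a single trace.

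\subsection{Gaussian matrices from long words.}
Call a sequence of Borel bijections $\Phi=\Phi_N$ of $U(N)^L$, with positive Jacobians $J_N$ relative to $\PP$, \emph{admissible} if the following holds for every asymptotically free sequence $u=u^{(N)}$: the sequence $\Phi(u)$ is asymptotically free, and $\log J_N(u)=o(N^2)$. Choosing worst points shows that both statements are then uniform on asymptotically free families. Compositions of admissible maps are admissible.

\begin{lem}\label{flow}
For every $\epsilon>0$ there is $w\in\FF_3$ with the following property. For each $L\ge4$ there is an admissible map $\Phi$ of $U(N)^L$, changing only the coordinates $1$ and $L$, such that along asymptotically free sequences
\[
\limsup_N\|\Phi(u)_1-u_1\|_2\le\epsilon,\qquad\limsup_N\|\Phi(u)_L-w(u_1,u_2,u_3)\|_2\le\epsilon .
\]
\end{lem}

\begin{proof}
\emph{The word.} Put $b_j=u_2^ju_3u_2^{-j}$, $g_0=1$ and $g_j=u_1b_1\cdots u_1b_j$. Let $w=g_\nu$ and $\Lambda=\sum_{j<\nu}g_j$. The elements $g_1,\dots,g_{\nu-1}$ are free, so $\Lambda/\sqrt\nu$ converges in $*$-distribution to a circular element as $\nu\to\infty$. The modulus of a circular element has no atom at $0$. Hence $\lambda=\Lambda^*(\Lambda\Lambda^*+\sqrt\nu)^{-1}$ satisfies $\|\Lambda\lambda-1\|_2\to0$, while $\|\lambda\|\le\nu^{-1/4}$. Fix a large $\nu$ and truncate the Fourier series of $\lambda$, which has real coefficients. We obtain $\lambda\in\mathbb R[\FF_3]$ with
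\begin{equation}\label{lam}
\|\lambda\|_2\le\epsilon/\pi,\qquad\|\Lambda\lambda-1\|_2\le\epsilon/\pi .
\end{equation}

\emph{The flow.} Write $u_L=e^{iY}$ with the spectrum of $Y$ in $(-\pi,\pi]$. Put $Y_g=gYg^{-1}$ for $g\in\FF_{L-1}$, and $\zeta\cdot Y=\sum_g\zeta(g)Y_g$ for $\zeta\in\mathbb R[\FF_{L-1}]$. Keep $u_2,\dots,u_L$ fixed and solve
\[
\dot u_1=i(\lambda\cdot Y)u_1 .
\]
The solution is unitary for all times, and $\dot w=i((\Lambda\lambda)\cdot Y)w$ by the Leibniz rule.

First let $u_1,\dots,u_L$ be free Haar unitaries. Then the $Y_g$ are free and centered. Let $\partial$ be the derivation of $\mathbb C[\FF_{L-1}]*\mathbb C[Y]$ that generates the flow. We claim that $\tau\circ\partial=0$. We have $\partial g=iD_gg$ and $\partial Y_g=i[D_g,Y_g]$, where $D_g$ is a real linear combination of the $Y_h$. The algebra is spanned by elements $Qg$, with $Q$ a polynomial in the $Y_h$. If $g\ne1$, then $\partial(Qg)$ has the form $Q'g$, so its trace is zero. On $Q$ itself, $\partial$ is a finite linear combination of derivations which send one variable $Y_h$ to $i[Y_{h'},Y_h]$ and kill the others. Each of these generates the conjugation of $Y_h$ by $e^{itY_{h'}}$, which preserves the joint law of the free family. This proves the claim.

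Moments are real analytic in time, so the flow preserves the law of $(u_1,\dots,u_{L-1},Y)$. Since $\|\zeta\cdot Y\|_2\le\pi\|\zeta\|_2$, differentiating $u_1(t)$ and $e^{-itY}w(t)$ and using \eqref{lam} gives
\begin{equation}\label{move}
\|u_1(1)-u_1(0)\|_2\le\epsilon,\qquad\|u_L^{-1}w(1)-w(0)\|_2\le\epsilon .
\end{equation}
The equation is polynomial, so its solutions pass to tracial ultraproducts. Thus an asymptotically free sequence of matrices stays asymptotically free at each time, and it satisfies \eqref{move} in the limit.

\emph{The Jacobian.} Let $(E_a)$ be a basis of $M_N^{sa}$ which is orthonormal for $\Tr$. The vector fields $iE_au_1$ have divergence zero. The derivative of $Y_g$ along $iE_au_1$ is a sum of terms $\pm i[\gamma E_a\gamma^{-1},Y_g]$, where $\gamma$ is a prefix of $g$. Pairing such a term with $E_a$ and summing over $a$ gives
\[
\pm i\big(\Tr(\gamma)\Tr(\gamma^{-1}Y_g)-\Tr(Y_g\gamma)\Tr(\gamma^{-1})\big).
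\]
This vanishes if $\gamma=1$. If $\gamma\ne1$, it is $o(N^2)$ along asymptotically free sequences, and it is always $O(N^2)$. The divergence of our vector field is a fixed linear combination of these terms. By Liouville's formula and dominated convergence, the time one map has Jacobian $e^{o(N^2)}$.

Let $\Phi$ be the time one map followed by the substitution $u_L\mapsto u_L^{-1}w$. The substitution preserves Haar measure and asymptotic freeness, so \eqref{move} finishes the proof.
\end{proof}

Let $\gamma_N$ be the law of a pair $\bG=(G,G')$ of $2k\times m$ arrays of independent Ginibre matrices. Give such pairs the norm $\max(\|G\|_2,\|G'\|_2)$, and let $\mathcal A^\epsilon$ denote the closed $\epsilon$-neighborhood of a set $\mathcal A$.

\begin{prop}\label{digits}
For every $m$ and $\epsilon>0$ there is $K=K(m,\epsilon)$ with the following property. For each $k$ divisible by $3$ there is a pair $\bG(y)$ of $2k\times m$ arrays with entries in $\mathbb C[\FF_k]$, which has norm at most $2$ and is $K$-Lipschitz on $U(N)^k$, such that for every asymptotically free family $\Theta_N$
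\[
\PP\{y\in\Theta_N:\bG(y)\in\mathcal A\}\le e^{o(N^2)}\gamma_N(\mathcal A^\epsilon),
\]
uniformly over Borel sets $\mathcal A$.
\end{prop}

It is essential that $K$ does not depend on $k$.

\begin{proof}
Let $L=24m+3$ and $\epsilon'>0$. Apply Lemma \ref{flow} to the coordinates $4,5,\dots,L$ in turn, with precisions $\epsilon_j$ and words $w_j$. Choose these in decreasing order of $j$, with $\epsilon_j$ small compared with $\epsilon'/L$ and with $\epsilon'/(L|w_i|)$ for all $i>j$. The composition $\Phi$ is admissible, and along asymptotically free sequences we eventually have
\begin{equation}\label{words}
\|\Phi(u)_j-w_j(u_1,u_2,u_3)\|_2\le\epsilon'\qquad(4\le j\le L).
\end{equation}

Let $f_0:\mathbb T\to[-2,2]$ be the monotone function of $|\arg z|$ which sends Haar measure to the semicircle law. Choose a real trigonometric polynomial $f$ with $|f|\le2$ and $|f-f_0|\le\epsilon/8$. Then take $\epsilon'\le\epsilon/(8\operatorname{Lip}f)$. Split $y$ into $k/3$ triples, and on each triple evaluate the $12m$ elements
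\[
(f(w_{2j+2})+if(w_{2j+3}))/\sqrt2,\qquad1\le j\le12m .
\]
Put half of them in $G(y)$ and half in $G'(y)$. The norm bound and the Lipschitz bound are clear, since our norms are averages.

Let $\mathcal Y=\{y\in\Theta_N:\bG(y)\in\mathcal A\}$. Complete each triple to an $L$-tuple with independent Haar unitaries. By asymptotic freeness, there is an asymptotically free family of completed tuples whose fiber over each $y\in\Theta_N$ has measure at least $1/2$. Take its part over $\mathcal Y$ and apply $\Phi$ to each $L$-tuple. The image $\mathcal Y'$ satisfies $\PP(\mathcal Y')\ge e^{-o(N^2)}\PP(\mathcal Y)$.

Given a Haar unitary $v$, replace the ordered eigenvalues of $f_0(v)$ by those of an independent GUE matrix. The result is a GUE matrix. On $\mathcal Y'$ the spectral measures of all coordinates converge uniformly to Haar measure. So, with conditional probability at least $1/2$, all these replacements change $f_0(v)$ by at most $\epsilon/8$ in $\|\cdot\|_2$. Combine the GUE matrices in pairs to form Ginibre matrices. By \eqref{words}, the resulting arrays are within $\epsilon$ of $\bG(y)\in\mathcal A$. Hence $\gamma_N(\mathcal A^\epsilon)\ge\PP(\mathcal Y')/2$.
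\end{proof}

\subsection{Approximate intertwiners.}
Let $\ell$ be a large integer and let $k\ge\ell$. Put
\[
\sigma=\ell^{-1/2},\qquad s=(\log\ell)^{-1/2},\qquad\eta=2\big(\sigma^{1/4}+\sqrt{2s}\big).
\]
All three tend to $0$ as $\ell\to\infty$. For $x,x'\in U(N)^k$ define the \emph{affinity}
\[
\alpha(x,x')=\max\{\|v\|_2:v\in M_N,\ \|v\|\le1,\ \|xv-vx'\|_2\le\sigma\}.
\]
Since $\|xv-vx'\|_2=\|x'v^*-v^*x\|_2$, the affinity is symmetric. It is unchanged if either argument is conjugated by a unitary, and $\alpha(x,x)=1$. Replacing $v$ by $v/2$ shows that
\begin{equation}\label{half}
\alpha(x,x'')\ge\alpha(x,x')/2\qquad\text{if }\|x'-x''\|_2\le\sigma .
\end{equation}
Call $x$ \emph{irreducible} if $\|exf\|_2>2\sqrt\sigma$ for all projections $e,f$ with $\tr e\ge1/2$ and $\tr f\ge s$.

\begin{lem}\label{aff}
The tuples which are not irreducible have measure at most $\exp\big((C-\frac14\sqrt{\log\ell})kN^2\big)$. If $x$ is irreducible, then:
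\begin{enumerate}
\item for every $x'$ there is a unitary $u$ with $\|x-ux'u^*\|_2\le3\eta/\alpha(x,x')$;
\item $\alpha(x,x')\alpha(x',x'')\le2\alpha(x,x'')+\eta$ for all $x',x''$;
\item $\PP\{x':\alpha(x,x')\ge a\}\le(C\sigma/a)^{kN^2}$ if $a\ge4\eta$.
\end{enumerate}
\end{lem}

\begin{proof}
For the first assertion we may take $e,f$ of ranks $\lceil N/2\rceil$ and $\lceil sN\rceil$. Pass to $\sqrt\sigma$-nets of such projections and apply Lemma \ref{vol}(3). The resulting bound is $(3/\sqrt\sigma)^{4N^2}C^{kN^2}(4\sqrt\sigma)^{ksN^2}$, which suffices since $k\ge\ell$.

Let $x$ be irreducible, and let $v$ be a contraction with $\|xv-vx'\|_2\le\sigma$. Then $\|xvv^*-vv^*x\|_2\le2\sigma$. So $\|exf\|_2\le2\sqrt\sigma$ whenever $e,f$ are spectral projections of $vv^*$ for sets at distance at least $\sqrt\sigma$. It follows that all but $2sN$ eigenvalues of $vv^*$ lie within $\sqrt\sigma$ of their median. Consequently all but $2sN$ singular values of $v$ lie within $\eta$ of $\|v\|_2$, and
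\[
\big\|v-\|v\|_2u\big\|_2\le\eta ,
\]
where $v=u|v|$ with $u$ unitary. This gives (1). If $v$ and $v'$ realize $\alpha(x,x')$ and $\alpha(x',x'')$, then $vv'/2$ is a competitor for $\alpha(x,x'')$, and $\|vv'\|_2\ge\|v\|_2\|v'\|_2-\eta$. This gives (2).

For (3), fix a $\sigma$-net of the contractions. For each $x'$ in question there is a net point $v$ with $\|xv-vx'\|_2\le3\sigma$, such that $e=1_{[a/2,1]}(|v|)$ has corank at most $2sN$. If $x'$ and $x''$ share the same $v$, then $v(x'-x'')$ and $(x'-x'')v^*$ have $\|\cdot\|_2$-norm at most $6\sigma$. Hence $e(x'-x'')$ and $(x'-x'')e$ have $\|\cdot\|_2$-norm at most $12\sigma/a$. Subdivide further, using a $\sigma$-net for each corner $e^\perp x_i'e^\perp$. Each piece has diameter at most $26\sigma/a$. Since $s^2\log\ell=1$, the number of pieces is at most $(3/\sigma)^{2N^2+8s^2kN^2}\le e^{10kN^2}$. Now apply Lemma \ref{vol}(1).
\end{proof}

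\subsection{A rapidly varying unitary.}
Let $\mathcal B=\{g\in U(N):\|g-1\|\le\sigma\}$.

\begin{lem}\label{walk}
For each $\ell\ge2$ there are $k\ge\ell$ divisible by $3$ and a $2k\times2k$ unitary matrix $M(x,g)$ over $\mathbb C[\FF_{2k}]$ with the following properties, for all $N$ and all $x,x'\in U(N)^k$.
\begin{enumerate}
\item If $g,g'\in\mathcal B^k$, then $|\tr(M(x,g)M(x',g')^*)|\le5\alpha(x,x')+4/\ell$.
\item If $g,h$ are independent and uniform on $\mathcal B^k$, and $xh=(x_ih_i)$, then $\EE M(xh,g)=\kappa M(x,1)$ for a number $\kappa\in[\frac12,1]$.
\end{enumerate}
\end{lem}

\begin{proof}
Take a prime $p\ge\ell^4$ with $p\equiv5\pmod{12}$. By \cite{LPS} there is a connected bipartite $(p+1)$-regular graph of girth greater than $4\ell+2$ whose nontrivial eigenvalues have modulus at most $2\sqrt p$. Let $I$ be its set of edges and put $2k=|I|$, a multiple of $p+1$ and hence of $6$.

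The normalized Paley conference matrix is an orthogonal matrix of order $p+1$ with zero diagonal and with all other entries $\pm p^{-1/2}$. Let $O_1$ act on $\mathbb C^I$ by this matrix on the edges at each left vertex, and define $O_2$ in the same way at the right vertices. Index the $2k$ unitaries $X=(x,g)$ by $I$ and put
\[
M(x,g)=(\operatorname{diag}(X)\,O_1O_2)^\ell .
\]
The terms of this product correspond to non-backtracking walks with $2\ell+1$ edges. By the girth condition, such a walk has distinct edges and is determined by its first and last edges. So each entry of $M$ is either zero or $\pm p^{-\ell}$ times a product of $\ell$ distinct letters $X_i$.

A uniform element of $\mathcal B$ has mean $\kappa_01$, where $\kappa_0$ is real and $1-\sigma^2/2\le\kappa_0\le1$. This proves (2), with $\kappa=\kappa_0^\ell$.

For (1), let $P_i$ be the matrix of squared entries of $O_i$, and let $E_i$ be the projection which averages over the edges at each left ($i=1$) or right ($i=2$) vertex. Let $\Pi$ be the projection onto constants. Then $\|P_i-E_i\|\le1/p$ and $\|E_1E_2-\Pi\|\le2/\sqrt p$, so $\|P_1P_2-\Pi\|\le4/\ell^2$. Define a unitary $\mathcal D$ on $L^2(I;M_N)$ by $(\mathcal Df)_i=X_if_iX_i'^*$. Since each entry of $M$ comes from at most one walk,
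\[
\tr(M(x,g)M(x',g')^*)=\langle(\mathcal DP_1P_2)^\ell1,1\rangle .
\]
Up to an error $4/\ell$ this equals $\tr v_\ell$, where $v_0=1$ and $v_{j+1}=|I|^{-1}\sum_iX_iv_jX_i'^*$. The $v_j$ are contractions, and
\[
\|v_j\|_2^2-\|v_{j+1}\|_2^2=|I|^{-1}\sum_i\|X_iv_jX_i'^*-v_{j+1}\|_2^2 .
\]
For some $j<\ell$ this is at most $\sigma^2$. The half of the sum containing $g,g'$ gives $\|v_j-v_{j+1}\|_2\le(2+\sqrt2)\sigma$. The other half then gives $\|xv_j-v_jx'\|_2\le5\sigma$. Hence $|\tr v_\ell|\le\|v_j\|_2\le5\alpha(x,x')$.
\end{proof}

\subsection{The energy.}
Given $m$ and $\ell$, take $k$ and $M$ from Lemma \ref{walk}, and take $\bG(y)$ from Proposition \ref{digits} with $\epsilon=1/(5\sqrt m)$. Put $d=2kN^2$. For a matrix $Q$ of order $2kN$ define
\[
H(Q,\bG)=\frac{N}{d\sqrt m}\operatorname{Re}\Tr(QGG'^*),\qquad H(x,y)=H(M(x,1),\bG(y)).
\]
Thus $H(x,y)$ is the normalized trace of a fixed polynomial in $x,y$. By the Cauchy--Schwarz inequality, $|H(Q,\bG)|\le\sqrt m\,\|Q\|\|G\|_2\|G'\|_2$. In particular,
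\begin{equation}\label{Hlip}
|H(Q,\bG)-H(Q,\bG_1)|\le\|Q\|\qquad\text{if }\|\bG\|\le2\text{ and }\|\bG-\bG_1\|\le\epsilon .
\end{equation}
Integrating first over $G'$ and then over $G$ shows that, if $t^2\|Q\|^2\le2m$, then
\begin{equation}\label{laplace}
\int e^{tdH(Q,\bG)}\,d\gamma_N=\det\Big(1-\frac{t^2}{4m}Q^*Q\Big)^{-mN}\le e^{t^2d\|Q\|_2^2/2}.
\end{equation}
For an asymptotically free family $\Theta=(\Theta_N)$ in $U(N)^k$, put
\[
\Delta_N(\Theta,E)=\{(x^1,x^2,x^3)\in\Theta_N^3:H(x^i,x^{i+1})\ge E\text{ for all }i\in\mathbb Z/3\}.
\]

\subsection{The total volume.}

\begin{lem}\label{mix}
There is an absolute constant $C_1\ge1$ with the following property. Let $b\ge1$, and let $m,\ell$ be large in terms of $b$. For every asymptotically free family $\Theta$, all large $N$, and all Borel sets $\mathcal Y,\mathcal Z\subset\Theta_N$ of measure at least $e^{-bd}$,
\[
\PP\{(y,z)\in\mathcal Y\times\mathcal Z:H(y,z)\ge\sqrt b\}\ge e^{-C_1bd}.
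\]
\end{lem}

\begin{proof}
Let $J=\lceil e^{C_2bd}\rceil$, where the absolute constant $C_2$ is chosen below. Sample $y_1,\dots,y_J$ independently and uniformly from $\mathcal Y$, and put $M_i=M(y_i,1)$. For large $\ell$, Lemma \ref{aff} shows that $\alpha(y_i,y_j)\ge1/20$ has probability at most $J^{-2}$ when $i\ne j$. By Lemma \ref{walk}(1), with probability at least $1/2$ we have $\|M_i-M_j\|_2\ge1$ for all $i\ne j$. Fix such a sample.

Let $\bG$ have law $\gamma_N$. If $\|Q\|\le2$ and $\|Q\|_2\ge1$, the probability that $\|QG\|_2^2\le1/2$ is at most
\[
e^{md/8}\det(1+Q^*Q/4)^{-mN}\le e^{-md/25}.
\]
The probability that $\|G\|_2^2>2$ is also at most $e^{-md/25}$. Exclude these events for all $Q=M_i-M_j$ with $i\ne j$, and condition on $G$. The variables $H(M_i,\bG)$ are then jointly Gaussian and centered. They have variance at most $1/d$, and their differences have variance at least $1/(4d)$.

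By Sudakov's minoration \cite{LT}, their maximum has mean at least $C^{-1}\sqrt{(\log J)/d}$. Choose $C_2$ so that this is at least $4\sqrt b$. Gaussian concentration now gives, for large $m$,
\[
\gamma_N\{\max_iH(M_i,\bG)\le2\sqrt b\}\le e^{-2bd}+J^2e^{-md/25}\le2e^{-2bd}.
\]
By \eqref{Hlip} and Proposition \ref{digits}, the points $z\in\Theta_N$ with $\max_iH(y_i,z)<\sqrt b$ have measure at most $e^{-2bd+o(N^2)}\le\PP(\mathcal Z)/2$. Averaging over the sample, we find that a fraction at least $1/(4J)$ of $\mathcal Y\times\mathcal Z$ satisfies $H\ge\sqrt b$. Take $C_1=C_2+3$.
\end{proof}

\begin{lem}\label{lower}
Let $E\ge1$ and $B=2C_1^2E^2$, and let $m,\ell$ be large in terms of $E$. If $\PP(\Theta_N)\to1$, then $\PP(\Delta_N(\Theta,E))\ge e^{-Bd}$ for large $N$.
\end{lem}

\begin{proof}
For $x\in\Theta_N$ put
\[
\mathcal Y_x=\{y\in\Theta_N:H(x,y)\ge E\},\qquad\mathcal Z_x=\{z\in\Theta_N:H(z,x)\ge E\}.
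\]
The set of $x$ with $\PP(\mathcal Y_x)<e^{-C_1E^2d}$ has measure less than $e^{-E^2d}$. Otherwise this set and $\Theta_N$ would contradict Lemma \ref{mix} with $b=E^2$. The same holds for $\mathcal Z_x$. For each remaining $x$, apply Lemma \ref{mix} to $\mathcal Y_x$ and $\mathcal Z_x$ with $b=C_1E^2$, and integrate over $x$.
\end{proof}

\subsection{The volume of a component.}

\begin{lem}\label{upper}
Let $E$ be a large enough absolute constant and $B=2C_1^2E^2$. Let $m$ be large, and let $\ell$ be large in terms of $m$. For every asymptotically free family $\Theta$ and all large $N$, each $(\sigma/2)$-connected set $\mathcal C\subset\Delta_N(\Theta,E-1)$ has measure at most $e^{-2Bd}$.
\end{lem}

\begin{proof}
Fix $C$ which works in Lemmas \ref{vol} and \ref{aff}, and put
\[
T=\lceil4000C_1^2\rceil,\qquad\theta=\frac1{200T},\qquad a=\theta^T .
\]
Take $E\ge40$ with $E^2\ge400\log(4C^2/a)$, and take $m\ge(ET)^2$. Then take $\ell\ge10T$ so large that $\eta\le a/16$ and $6K(m,\epsilon)\eta/a\le\epsilon$, and that both measure bounds in Lemma \ref{aff}, with this $a$, are at most $e^{-3Bd}$.

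The points of $\mathcal C$ at which some $x^i$ is not irreducible have measure at most $3e^{-3Bd}$. Call the other points \emph{regular}. Suppose that some regular point has $\alpha(x^1,\tilde x^1)\ge a$ for all $(\tilde x^1,\tilde x^2,\tilde x^3)\in\mathcal C$. Then $\PP(\mathcal C)\le e^{-3Bd}$ and we are done. So we assume that there is no such point, and we bound the measure of the regular points by a first moment argument.

\emph{The first moment.} Let $x_1',\dots,x_T'$ be Haar distributed in $U(N)^k$, and let $g_1,\dots,g_T$ be uniform on $\mathcal B^k$, all independent. Put $Q=\sum_tM(x_t',g_t)$. For irreducible $x$ and $y\in\Theta_N$, let $\Psi(x,y)$ be the probability that
\begin{equation}\label{ridge}
\alpha(x,x_t')\ge a/4\ \text{ for all }t,\qquad\|Q\|_2^2\le2T,\qquad H(Q,\bG(y))\ge ET/8 .
\end{equation}
Put $\Psi=0$ for all other pairs. We have $\|Q\|\le T$ and $ET/8-T\ge ET/10$. If $\|Q\|_2^2\le2T$, then \eqref{laplace} with parameter $E/20$ gives $\gamma_N\{H(Q,\bG)\ge ET/10\}\le e^{-E^2Td/400}$. Integrate first over $y$, using \eqref{Hlip} and Proposition \ref{digits}, and then over the $x_t'$, using Lemma \ref{aff}(3). This gives
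\begin{equation}\label{first}
\int\Psi\,d\PP\le(4C\sigma/a)^{Td/2}e^{-E^2Td/400+o(N^2)}.
\end{equation}

\emph{A lower bound at regular points.} Let $(x^1,x^2,x^3)$ be regular. Follow a chain in $\mathcal C$ from this point until, for the first time, one of the three affinities with the starting point falls below $a$. Suppose this happens for the index $i$, and write $x=x^i$, $y=x^{i+1}$. By \eqref{half}, all three affinities are at least $a/2$ on this part of the chain.

For $1\le t\le T$, let $(x_t,y_t)$ be the coordinates $i,i+1$ of the first point of the chain with $\alpha(x,x_t)<\theta^t$. Then $\alpha(x,x_t)\ge\theta^t/2$. Lemma \ref{aff}(2) gives
\begin{equation}\label{apart}
\alpha(x_t,x_{t'})\le\frac{2\theta^{t'}+\eta}{\theta^t/2}\le6\theta\qquad(t<t').
\end{equation}
By Lemma \ref{aff}(1), we can conjugate each pair $(x_t,y_t)$ so that $\|y_t-y\|_2\le6\eta/a$. This changes neither the affinities nor $H(x_t,y_t)$. Now $\bG(y_t)$ is within $\epsilon$ of $\bG(y)$, so \eqref{Hlip} gives $H(x_t,y)\ge E-2\ge E/2$.

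Take $x_t'=x_th_t$, with the $h_t$ independent and uniform on $\mathcal B^k$. By \eqref{half} and \eqref{apart}, we have $\alpha(x,x_t')\ge a/4$, and $\alpha(x_t',x_{t'}')\le24\theta$ for $t\ne t'$. By Lemma \ref{walk}(1), each cross term in $\|Q\|_2^2$ has modulus at most $120\theta+4/\ell\le1/T$. Thus the first two conditions in \eqref{ridge} always hold. By Lemma \ref{walk}(2), $H(Q,\bG(y))$ has mean at least $ET/4$. It is bounded by $4T\sqrt m$, so the third condition holds with probability at least $E/(32\sqrt m)$. By Lemma \ref{vol}(2), the law of $(x_t')_t$ has density at most $(C/\sigma)^{Td/2}$. Therefore
\[
\Psi(x^i,x^{i+1})\ge\frac{E}{32\sqrt m}(\sigma/C)^{Td/2}.
\]

The powers of $\sigma$ here and in \eqref{first} cancel. By Markov's inequality, summed over the three values of $i$, the regular points have measure at most
\[
(4C^2/a)^{Td/2}e^{-E^2Td/400+o(N^2)}\le e^{-E^2Td/800+o(N^2)}\le e^{-5Bd/2+o(N^2)} .
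\]
This proves the lemma.
\end{proof}

\subsection{A single trace potential.}

\begin{proof}[Proof of Theorem \ref{unitary}]
Fix $E,m,\ell$ for which Lemmas \ref{lower} and \ref{upper} hold. Put $n_0=3k$ and $b=2kB$, so that $Bd=bN^2$. Let $\mathcal K$ be the compact set of laws of $(x^1,x^2,x^3)$ under which each $x^i$ is a free Haar $k$-tuple and $H(x^i,x^{i+1})\ge E$ for all $i$.

By Lemma \ref{lower}, the tuples with law in any given neighborhood of $\mathcal K$ have measure at least $e^{-bN^2}$ for large $N$. There is also $\delta\in(0,\sigma/2]$ such that, for large $N$, every $\delta$-connected set of tuples with laws within $3\delta$ of $\mathcal K$ has measure at most $e^{-2bN^2}$. Indeed, a sequence of counterexamples with $\delta\to0$ and $N\to\infty$ would eventually lie in $\Delta_N(\Theta,E-1)$ for some asymptotically free family $\Theta$, contrary to Lemma \ref{upper}.

Let $f$ be a continuous function on the space of laws, with values in $[0,2b]$, which is $0$ on $\mathcal K$ and $2b$ at distance at least $\delta$ from $\mathcal K$. On a $\delta$-cluster $\mathcal C$, either $f=2b$ throughout or all laws are within $3\delta$ of $\mathcal K$. In both cases $\int_{\mathcal C}e^{-N^2f}d\PP\le e^{-2bN^2}$.

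It now suffices to find $F=P^*P$ such that
\begin{equation}\label{single}
\PP\{|\tr F-f|\ge1\}\le e^{-2bN^2}\qquad\text{for large }N.
\end{equation}
Indeed, since $F\ge0$, the integral of $e^{-N^2\tr F}$ over a cluster is then at most $2e^{-(2b-1)N^2}$. Its integral over $\{f<1\}$ is at least $\frac12e^{-(b+2)N^2}$, and $b\ge5$.

Let $\mathcal F$ be the compact set of those laws which have no neighborhood of probability at most $e^{-3bN^2}$ for all large $N$. We claim that every $\tau\in\mathcal F$ generates a factor. Suppose that $W^*(\tau)$ has a central projection of trace $t\in(0,\frac12]$, and let $\rho>0$. If the law of $z$ is close enough to $\tau$ and $N$ is large, there is a projection $e$ of rank $r=\lfloor tN\rfloor$ with $\|eze^\perp\|_2\le\rho$. Such projections have a $2\rho$-net of size $(3/\rho)^{2rN}\le(3/\rho)^{4r(N-r)}$, obtained from a net of $N\times r$ isometries. Since $n_0\ge3$, Lemma \ref{vol}(3) bounds the probability by $C^{n_0N^2}\rho^{2r(N-r)}$. Taking $\rho$ small shows that $\tau\notin\mathcal F$.

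On $\mathbb C[\FF_{n_0}]$ put
\[
\mathcal E(w)=\frac w2+\frac1{4n_0}\sum_j(z_jwz_j^*+z_j^*wz_j).
\]
For $\tau\in\mathcal F$ this is a positive contraction of $L^2(\tau)$ whose fixed vectors are the scalars. So $\|\mathcal E^j(w)-\tau(w)\|_{L^2(\tau)}$ decreases to $0$. By Dini's theorem the convergence is uniform on $\mathcal F$.

Approximate $\sqrt f$ uniformly by a polynomial in finitely many moments $\tau(w_i)$, and substitute $\mathcal E^j(w_i)$ for $\tau(w_i)$. Since $\mathcal E$ contracts the operator norm, for large $j$ we obtain $P$ with $\|P-\sqrt{f(\tau)}\|_{L^2(\tau)}$ uniformly small on $\mathcal F$. Then the compact set $\{\tau:|\tau(P^*P)-f(\tau)|\ge1\}$ is disjoint from $\mathcal F$. It is covered by finitely many sets of probability at most $e^{-3bN^2}$, which gives \eqref{single}.
\end{proof}

\section{Application to perturbations of the semicircle law.}

From Section 3 we keep only $n_0$, $P$, $F$ and $\delta$; the other letters are free for reuse. Write $P$ as a $*$-polynomial without constant term, by replacing $1$ with $z_1z_1^*$. Put $h=n_0+2$ and $K=\|F\|+3$, where the norm is that of the full group $C^*$-algebra. Then
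\[
Z_N(F):=\int e^{-N^2\tr F}d\PP\ge e^{-(K-3)N^2}.
\]
We may assume that $\varepsilon\le1$. We shall choose small numbers $\eta,\theta,\kappa,\lambda$, in this order. The unitary model will live in a corner of trace about $\lambda$, where its potential has gradient $O(\sqrt\lambda)$.

\subsection{Small wells near the edge of the spectrum.}

\begin{lem}\label{wells}
Given $\kappa>0$, there are $\psi_1,\dots,\psi_h\in C_c^\infty((2,3))$, with values in $[0,1]$ and disjoint supports, such that the following holds for all small $\lambda>0$. There is a bounded $C^1$ function $W_1$ with $|W_1'|\le\varepsilon/8$ for which, in the one-matrix model with potential $x^2/2+W_1(x)$:
\begin{enumerate}
\item the event $\|X_1\|\le3$ has probability $e^{-o(N^2)}$;
\item for large $N$, outside an event of probability at most $e^{-K\lambda^2N^2}$, each $\psi_i(X_1)$ has rank at most $(1+\kappa)\lambda N$ and has the eigenvalue $1$ with multiplicity at least $(1-\kappa)\lambda N$.
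\end{enumerate}
\end{lem}

\begin{proof}
Write $U_\nu(x)=\int\log|x-y|\,d\nu(y)$ and let $\nu_0$ be the semicircle law. The function $J=x^2/2-1-2U_{\nu_0}$ vanishes on $[-2,2]$ and is positive elsewhere, and $J'(x)=\sqrt{x^2-4}$ for $x>2$. For a signed measure $\rho$ of mass zero, put
\[
D(\rho)=-\iint\log|x-y|\,d\rho\,d\rho=\int_0^\infty|\hat\rho(y)|^2\frac{dy}y .
\]
By the Cauchy--Schwarz inequality, $|\int\psi\,d\rho|$ is at most a constant times $\|\psi\|_{H^{1/2}}D(\rho)^{1/2}$.

Take a small $t>0$ and equally spaced points $x_1,\dots,x_h$ in $(2,2+t)$. Points have zero logarithmic capacity. So there are functions $\psi_i$ as in the statement, supported in $(2,2+t)$ and equal to $1$ on $[x_i-2s,x_i+2s]$ for some small $s>0$, whose $H^{1/2}$ norms are so small that
\[
\Big|\int\psi_i\,d\rho\Big|\le\frac{\kappa}{3\sqrt{K+1}}D(\rho)^{1/2}.
\]
Choose a smooth function $\varphi:\mathbb R\to[0,1]$, supported in $(2,2+t)$, with $\varphi'=O(h/t)$, which equals $1$ exactly on the intervals $[x_i-s,x_i+s]$. Let $\nu_i$ be the semicircle law on the $i$-th interval. Put
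\[
\nu=(1-h\lambda)\nu_0+\lambda\sum_{i=1}^h\nu_i,\qquad W_1=2(U_\nu-U_{\nu_0})-J\varphi .
\]
Then $W_1'=O(h\sqrt t)+O(h\lambda/s)$, which is small if $t$ is small and then $\lambda$ is small.

The potential equals $2U_\nu+\omega+1$, where $\omega=J(1-\varphi)\ge0$ vanishes on the support of $\nu$. By \cite[Theorem 2.6.1]{AGZ}, the spectral measure satisfies a large deviation principle with speed $N^2$ and rate function
\[
\mathcal I(\nu')=D(\nu'-\nu)+\int\omega\,d\nu'.
\]
The minimizer $\nu$ is supported in $(-3,3)$. Restricting the eigenvalues to $[-3,3]$ therefore does not change the limiting free energy, which is (1).

Let $L_i$ be the closure of $\{0<\psi_i<1\}$; the function $\omega$ is bounded below there by a positive constant independent of $\lambda$. If $\mathcal I(\nu')\le(K+1)\lambda^2$, then $|\int\psi_i\,d\nu'-\lambda|\le\kappa\lambda/3$, and $\nu'(L_i)=O(\lambda^2)\le\kappa\lambda/3$. The large deviation upper bound, applied to the closed set where one of these quantities is at least $\kappa\lambda/2$, gives (2).
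\end{proof}

\subsection{The unitary model in a corner.}
Let $r$ be an odd function in $C_c^\infty(\mathbb R)$ with $0\le r\le1$ on $[0,\infty)$ and $r=1$ on $[\theta,1/\theta]$. For a matrix $a=u|a|$ put $\rho(a)=u\,r(|a|)$. This is the upper right block of $r\left(\begin{smallmatrix}0&a\\a^*&0\end{smallmatrix}\right)$. The function $r$ is a Lipschitz function of the Cayley transform, and Cayley transforms preserve the rank of a difference. Hence
\begin{equation}\label{rank}
\Tr|\rho(a)-\rho(a')|^2\le C_\theta\rk(a-a').
\end{equation}
For $1\le i<i'\le h$ and $1\le j\le n_0$ define
\begin{gather*}
Y_{ii'}=\lambda^{-1/2}\psi_i(X_1)X_2\psi_{i'}(X_1),\qquad\tilde z_j=\rho(Y_{1,j+1})\rho(Y_{j+1,j+2})\rho(Y_{1,j+2})^*,\\
W_2=\lambda P(\tilde z)^*P(\tilde z)\ge0 .
\end{gather*}
Let $\QQ$ be the measure under which $X_1$ follows the model of Lemma \ref{wells} and $X_2,\dots,X_n$ are independent GUE matrices, independent of $X_1$. Put $N'=\lfloor(1-\kappa)\lambda N\rfloor$.

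\begin{lem}\label{corner}
For suitable $\eta,\theta$ and $\kappa\le1/10$, and all small $\lambda$, the following holds. For every $R$ there is $\delta'>0$ such that, uniformly over $\delta'$-clusters $\mathcal C$ of tuples of norm at most $R$,
\[
\int_{\mathcal C}e^{-N\Tr W_2}d\QQ\le e^{-\frac45N'^2+o(N^2)}\int_{\max_j\|X_j\|\le5}e^{-N\Tr W_2}d\QQ .
\]
\end{lem}

\begin{proof}
Suppose that $X_1$ has the properties in Lemma \ref{wells}(2). Choose isometries $v_i:\mathbb C^{N'}\to\mathbb C^N$, measurably in $X_1$, with $\psi_i(X_1)v_i=v_i$. Given $X_1$, the blocks $a_{ii'}=\lambda^{-1/2}v_i^*X_2v_{i'}$, $i<i'$, are independent Ginibre matrices multiplied by a number in $[\frac12,1]$. Their polar parts $u_{ii'}$ are Haar unitaries independent of the $|a_{ii'}|$. Put $z_j=u_{1,j+1}u_{j+1,j+2}u_{1,j+2}^*$.

Let $\Omega$ be the event that $X_1$ is as above and that each $a_{ii'}$ has at most $\eta^2N'$ singular values outside $[\theta,1/\theta]$. The singular values of a Ginibre matrix satisfy a large deviation principle whose rate function is good and is infinite on measures with atoms \cite[\S5.5]{HP}. So for $\theta$ small, depending only on $\eta$ and $K$,
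\[
\QQ(\Omega^c)\le2e^{-KN'^2}\le e^{-N'^2}Z_{N'}(F).
\]
Conditionally on $\Omega$, the tuple $z$ is Haar distributed in $U(N')^{n_0}$.

Write $[a]=(\Tr(a^*a)/N')^{1/2}$. On $\Omega$, the matrix $Y_{ii'}-v_ia_{ii'}v_{i'}^*$ has rank at most $6\kappa\lambda N$. If $\kappa$ is small in terms of $\eta$ and $\theta$, then \eqref{rank} gives
\begin{equation}\label{rep}
[\tilde z_j-v_1z_jv_1^*]\le6\eta\qquad\text{on }\Omega .
\end{equation}
For small $\eta$ and $\kappa$ it follows that $|N\Tr W_2-N'^2\tr F(z)|\le N'^2/10$ on $\Omega$.

\emph{The right-hand integral.} Restrict to the part of $\Omega$ where the $X_j$ with $j\ne2$ and all the $a_{ii'}$ have norm at most $3$, and where $X_2$ has norm at most $4$ once its blocks $v_i^*X_2v_{i'}$, $i\ne i'$, are deleted. This event has probability $e^{-o(N^2)}$, and on it $\|X_2\|\le4+3h\sqrt\lambda\le5$. Conditionally on it, $z$ is still Haar distributed. So the right-hand integral is at least $e^{-N'^2/10-o(N^2)}Z_{N'}(F)$.

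\emph{The left-hand integral.} We claim that $z(\mathcal C\cap\Omega)$ lies in a $\delta$-cluster of $U(N')^{n_0}$. Assume that $\mathcal C$ meets $\Omega$. On the ball of radius $R$, $\tilde z$ is a uniform limit of polynomials in $X$. So, for small $\delta'$, each $\tilde z_j$ moves by at most $\eta$ in the norm $[\,\cdot\,]$ at each step of a chain. Also $\Tr w(\tilde z)/N'$ varies by at most $\eta^2$ over $\mathcal C$, for every nonconstant $*$-monomial $w$ of degree at most $1/\eta$.

Put $e=\tilde z_1\tilde z_1^*$. By \eqref{rep}, the quantities
\[
[e^2-e],\qquad[\tilde z_j\tilde z_j^*-e],\qquad[\tilde z_j^*\tilde z_j-e],\qquad|\Tr e/N'-1|
\]
are $O(\eta)$ on $\mathcal C\cap\Omega$, and hence on all of $\mathcal C$. For $X\in\mathcal C\setminus\Omega$, let $v$ be an isometry onto the span of the top $N'$ eigenvectors of $e$, and let $z_j$ be a unitary polar part of $v^*\tilde z_jv$. On $\Omega$ keep $v=v_1$ and the previous $z$. Then $[\tilde z_j-vz_jv^*]=O(\sqrt\eta)$ throughout $\mathcal C$.

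The laws of the tuples $z(X)$ thus form a set whose diameter tends to $0$ with $\eta$. At consecutive points of a chain, with isometries $v$ and $v'$, the two tuples are $O(\sqrt\eta)$-close after conjugation by the polar part of $v^*v'$. Conjugacy classes are connected. So, for $\eta$ small in terms of $\delta$, the union of the conjugacy classes of the $z(X)$ is a $\delta$-cluster. This proves the claim.

By Theorem \ref{unitary}, and since $W_2\ge0$, the left-hand integral is at most $\QQ(\Omega^c)+e^{-9N'^2/10}Z_{N'}(F)$. The lemma follows.
\end{proof}

\subsection{A polynomial potential.}
Put $\tilde W=W_1(X_1)+W_2$.

\begin{lem}\label{poly}
For small $\lambda$ there is a self-adjoint polynomial $W$ with $|\DD_jW|_A\le\varepsilon$ such that, for self-adjoint matrices of any size,
\begin{enumerate}
\item $\tr W\ge\tr\tilde W-\lambda^2/100$ everywhere, and $\tr W\le\tr\tilde W+\lambda^2/50$ if $\max_j\|X_j\|\le A$;
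\item for $V=\frac12\sum X_j^2+W$ and all integers $k\ge0$,
\[
\sum_j\tr(X_j^{2k+1}\DD_jV)\ge\frac12\sum_j\tr(X_j^{2k+2}-X_j^{2k}).
\]
\end{enumerate}
\end{lem}

\begin{proof}
Put $R=A+2$. By Duhamel's formula, a function whose derivative has integrable Fourier transform is Lipschitz on self-adjoint matrices for the trace norm, uniformly in the dimension. This applies to $r$ and to the $\psi_i$. On matrices with spectrum in a fixed interval it applies to every $C^2$ function, with a constant controlled by the $C^2$ norm.

Approximate the $\psi_i$ by real polynomials in $C^2([-R,R])$. Approximate $r$ by an odd real polynomial in $C^2([-4R/\sqrt\lambda,4R/\sqrt\lambda])$. If the approximations are close enough, these polynomials are bounded by $2$ on their intervals, and their trace norm Lipschitz constants are bounded independently of $\lambda$. Substitute them in the formula for $W_2$. The resulting self-adjoint polynomial has trace norm Lipschitz constant $O(\lambda\cdot\lambda^{-1/2})$ on the ball of radius $R$. By duality, its cyclic derivatives are $O(\sqrt\lambda)$ in the norm $|\cdot|_R$.

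Fix $\lambda$ small, and also approximate $W_1$ by a polynomial in $C^1([-R,R])$. We obtain a self-adjoint polynomial $W_0$, of some degree $D$, with $|\DD_jW_0|_R\le\varepsilon/2$ and with $|\tr(W_0-\tilde W)|\le\lambda^2/100$ on the ball of radius $R$. Put
\[
W=W_0+\sum_j\Big(\frac{X_j}{A+1}\Big)^{2q}.
\]
For large $q$, the statements about the ball of radius $A$ are clear.

For arbitrary $X$, let $X^\circ$ be obtained by truncating all eigenvalues to $[-R,R]$. Let $s_1\ge\dots\ge s_p$ be the moduli of those eigenvalues of $X_1\oplus\dots\oplus X_n$ which lie outside this interval. Each $X_j-X_j^\circ$ has rank at most $p$. Recall that the modulus of the trace of a product is at most the sum of the products of the ordered singular values of the factors. Telescoping therefore gives
\begin{gather*}
|\Tr(W_0(X)-W_0(X^\circ))|+|\Tr(\tilde W(X)-\tilde W(X^\circ))|\le C'\sum_ls_l^{D+1},\\
\sum_j\big|\Tr X_j^{2k+1}(\DD_jW_0(X)-\DD_jW_0(X^\circ))\big|\le C'\sum_ls_l^{2k+D+1},
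\end{gather*}
with $C'$ independent of $k$, $q$ and $N$. For $\tilde W$ we used $\psi_i(X_1)=\psi_i(X_1^\circ)$ and the Lipschitz bounds for $r$ and $W_1$.

Choose $q$ so large that $(s/(A+1))^{2q}\ge C's^{D+1}$ for all $s\ge R$. The last term of $W$ then absorbs both errors. This proves (1). It also bounds the left side of (2) from below by $\sum_j\tr(X_j^{2k+2}-|X_j|^{2k+1})$, and (2) follows.
\end{proof}

\subsection{Proofs of the main results.}

\begin{proof}[Proof of Theorem \ref{shatter}]
Take $W$ from Lemma \ref{poly}. Since $\tr W$ is bounded below, $\mu_V^{(N)}$ is well defined. For large $N$ we have $N'^2\ge\frac45\lambda^2N^2$. By Lemmas \ref{corner} and \ref{poly}(1), every $\delta'$-cluster $\mathcal C$ of tuples of norm at most $R$ satisfies
\[
\mu_V^{(N)}(\mathcal C)\le\exp\Big(-\frac45N'^2+\frac3{100}\lambda^2N^2+o(N^2)\Big)\le e^{-\lambda^2N^2/2}.\qedhere
\]
\end{proof}

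\begin{proof}[Proof of Theorem \ref{main}]
Lemma \ref{poly}(2) shows that $V$ is trapping in the sense of \cite[\S2]{GMS}. For such potentials it is proved there that, almost surely, the norms of the matrices are eventually bounded by a constant $R_0$, and every limit point of the empirical laws satisfies the Schwinger--Dyson equation. In particular the empirical laws are relatively compact.

Let $\tau$ be stably free, of norm at most $R$. By Lemma \ref{conn} and Theorem \ref{shatter}, it has an open neighborhood $\mathcal U$ with
\begin{equation}\label{rare}
\mu_V^{(N)}(\Gamma_{N,R}(\mathcal U))\le e^{-cN^2}\qquad\text{for large }N.
\end{equation}
Countably many such neighborhoods cover the stably free laws of norm at most $R_0$. By the Borel--Cantelli lemma, almost surely no limit point is stably free.

Put $p_V=\limsup_N(N^{-2}\log Z_N^V+\frac n2\log N)$, which is finite. The definition of $\chi$ gives $\chi_V(\tau)\le p_V$ for every bounded law. For stably free laws, \eqref{rare} improves this to $\chi_V(\tau)\le p_V-c$. Suppose that $\chi_V<p_V$ on the compact set of laws of norm at most $R_0$. A finite cover would then show that the ball of radius $R_0$ contributes to $Z_N^V$ at an exponential rate smaller than $p_V$. This is impossible, since the probability of that ball tends to $1$. So $p_V=\max\chi_V$. This proves (1) and (4), and shows that no maximizer is stably free.

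Maximizers also satisfy the Schwinger--Dyson equation \cite[\S3.7]{V3}. Let $\tau$ be a maximizer or a limit point. In both cases it is a limit of laws of matrices, so it satisfies the inequality of Lemma \ref{poly}(2). Put $m_k=\sum_j\tau(X_j^{2k})$. Then
\[
\frac12(m_{k+1}-m_k)\le\sum_j\sum_{a+b=2k}\tau(X_j^a)\tau(X_j^b)\le2\sum_{a+b=k}m_am_b ,
\]
where the odd moments were bounded by the Cauchy--Schwarz inequality. So $m_{k+1}\le5\sum_{a+b=k}m_am_b$. Comparison with the Catalan numbers gives $m_k\le n(20n)^k$. Hence $\|Z_j\|\le\sqrt{20n}\le A$, and (2) follows.

Finally, a tuple of at least two variables with finite free Fisher information generates a II$_1$ factor \cite{Da}. This completes the proof of (3).
\end{proof}

\begin{proof}[Proof of Corollary \ref{lip}]
Take $\delta$ from Theorem \ref{shatter} with $R=R_0$. By compactness there is $c_1>0$ such that, for each large $N$, some ball $\mathcal U$ of radius $\delta/2$ has $\mu_V^{(N)}(\Gamma_{N,R_0}(\mathcal U))\ge c_1$. The $\delta$-components of this set have exponentially small measure. They can therefore be grouped into two sets, each of measure at least $c_1/3$, at distance at least $\delta$ from each other.

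Let $\phi$ be the distance to the first set, truncated at $\delta$. It is $1$-Lipschitz, and its variance under $\mu_V^{(N)}$ is bounded away from zero. By the Gaussian Poincar\'e inequality, its variance under $F_*^{(N)}\mu^{(N)}$ is $O(N^{-2})$. The two standard deviations differ by at most the Wasserstein distance.
\end{proof}

\section{Open questions.}

\begin{enumerate}
\item Do the factors in Theorem \ref{main} embed in $L(\FF_n)$? Equivalently, is there a non-invertible transport map from the semicircle law? Connectedness of microstate spaces need not pass to subalgebras, so our argument does not answer this.
\item Uniform bounds on the Hessian give isomorphism theorems \cite{Je,JLS}, while a uniform bound on the gradient does not. Does smallness of $\DD W$ in some H\"older norm suffice?
\item Our potential has very high degree and is not explicit. Is there a shattered two-matrix model with a quartic potential?
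\item We do not know whether our matrix model has a unique limit law. Can shattering and convergence be proved for the same polynomial?
\end{enumerate}

\end{document}
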